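\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand\bbc{\mathbf C}
\newcommand\bbr{\mathbf R}
\newcommand\bbz{\mathbf Z}
\newcommand\bbd{\mathbf D}
\newcommand\ca{\mathcal}
\newcommand\ddb{i\partial\bar\partial}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\re{Re}

\begin{document}
\title{A Spectral Gap for Isomonodromic Deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Isomonodromic deformation along a family of Riemann surfaces makes the
fundamental group of the base act on the moduli space of unitary connections.
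We show that, for coprime rank and degree, this action has a spectral gap
whenever the family is algebraic and not isotrivial. The quadratic
Hamiltonians of the deformation force almost invariant functions to
concentrate on submanifolds. Complex geometry shows that these submanifolds
have expanding normal directions, and a volume estimate shows that such
expansion rules out the concentration.
\end{abstract}
\maketitle

\section{Introduction}

A flat connection on a Riemann surface can be carried along any deformation of
the surface with its monodromy unchanged. The resulting differential equations,
which go back to Painlev\'e and Schlesinger, define a flat symplectic connection
on the family of moduli spaces \cite{Boalch}. Krichever \cite{Krichever} and
Hurtubise \cite{Hurtubise} wrote them in Hamiltonian form in arbitrary genus,
with Hamiltonians modelled on the quadratic Hamiltonians of the Hitchin system.
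That is the local picture. Globally, one wants to know what happens to a solution
when it is continued around the loops of the base, and in particular how
thoroughly and how quickly it spreads through the phase space.

We study this for unitary connections. Let $\Sigma$ be a closed oriented surface
of genus $g\geq2$ with a marked point, and let $n\geq2$ and $k$ be coprime. Let
$N$ be the moduli space of flat $SU(n)$-connections on the complement of the
point, with holonomy $\exp(2\pi ik/n)I$ around it. It is a compact symplectic
manifold, and we write $\vol$ for its Liouville probability measure. By a
\emph{family} we mean a smooth projective family of curves of genus $g$, with a
section, over a smooth connected complex algebraic variety $S$. Isomonodromic
deformation gives an action of $\Gamma=\pi_1(S)$ on $N$, through the mapping
class group. If the family is isotrivial, $\Gamma$ acts through a finite group.

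\begin{theorem}\label{main}
For every family which is not isotrivial, the action of $\Gamma$ on $N$ has a
spectral gap: there are $\gamma_1,\dots,\gamma_m\in\Gamma$ and $c>0$ such that
$$\max_i\|f\circ\gamma_i-f\|_{L^2}\geq c\|f\|_{L^2}
\quad\text{whenever}\quad \int_Nf\,d\vol=0.$$
The same is true of the diagonal action on $N\times N$.
\end{theorem}

The theorem covers Kodaira fibrations, Teichm\"uller curves, the hyperelliptic
family and the universal family. It implies that the Liouville measure is the
only invariant mean, and that isomonodromic transport along the geodesics of a
base curve is exponentially mixing. We do not treat the singular moduli spaces of
non-coprime degree, or connections with further poles.

The earlier results known to us concern ergodicity or density. For the whole
mapping class group, ergodicity is due to Goldman \cite{Goldman} and
Pickrell--Xia \cite{PX}; for the Johnson and Torelli groups see
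\cite{FM,Bouilly}. Katzarkov, Pantev and Simpson \cite{KPS} raised the question
of density for algebraic families, and Banerjee \cite{Banerjee} recently proved
ergodicity for Lefschetz pencils of high degree. Forni and Goldman \cite{FG}
deduced mixing over the Teichm\"uller flow from the ergodicity of the whole
group; Veech groups are studied in \cite{FGLM2}. Small subgroups can fail to be
ergodic in closely related settings \cite{FGLM1,Saadi}.

A general criterion for a spectral gap is coexpansion on average, due to DeWitt,
Dolgopyat and Zhang \cite{DD,DDZ}. It asks that every covector grow under a
random walk, and it fails in our situation. For instance, let the curves be
cyclic covers, of prime degree not dividing $n$, of a fixed curve of genus two,
with moving branch points. The connections pulled back from the fixed curve form
a symplectic submanifold of $N$ which a subgroup of finite index fixes pointwise.
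For an arbitrary family one has no list of such exceptional sets, and $\Gamma$
need contain no Dehn twists.

Our approach avoids classifying them. As in \cite{DD}, the high frequencies of an
almost invariant function must lie along covectors which do not grow. Comparing
the isomonodromic flow with its leading term, a Hitchin flow, shows that such
covectors occur only over a proper analytic subset of $N$. Almost invariant
functions therefore concentrate near some submanifold $Y$. If the action is
isometric in the directions normal to $Y$, then theta functions vanishing along
$Y$ produce a nonconstant invariant function, contradicting ergodicity. If it is
not, then points escape from $Y$ so quickly that the orbits near $Y$ break up
into finite trees, and trees carry no almost invariant functions.

Section 2 sets up the variation of the K\"ahler structure of $N$, and section 3
treats the Hamiltonians. Section 4 proves ergodicity. Sections 5 and 6 deal with
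the two alternatives for $Y$. The last section assembles the proof and gives the
consequences.

\section{Unitary connections; the Hodge norm}

It suffices to prove the theorem after pulling the family back to a curve on
which it is not isotrivial. So we suppose that $S=\bbd/\Gamma$ is an algebraic
curve, uniformised by the disk, with hyperbolic area form $\eta$ of finite total
mass. Recall that a subharmonic function on $S$ which is bounded above is
constant.

We use the following standard facts \cite{NS,AB,Hitchin-flat}. The manifold $N$
is real analytic, connected and simply connected, of real dimension $2d$, and
$\Gamma$ acts by analytic symplectomorphisms. We scale the symplectic form
$\omega$ so that it is the curvature of a Hermitian line bundle $L$ with
connection. Each $\gamma\in\Gamma$ lifts to $L$, preserving metric and
connection, uniquely up to a constant phase. The curve $\Sigma_s$, $s\in\bbd$,
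gives $N$ a K\"ahler structure $(J_s,g_s)$ with K\"ahler form $\omega$,
equivariantly in $s$. The complex manifold $N_s=(N,J_s)$ is the projective moduli
space of stable bundles $V$ of rank $n$ and fixed determinant of degree $k$. Its
holomorphic cotangent space at $V$ is the space
$H^0(\Sigma_s,\End_0V\otimes K_{\Sigma_s})$ of traceless Higgs fields $\Phi$.

At each $x\in N$, the subspace $T^{0,1}_s\subset T_xN\otimes\bbc$ depends
holomorphically on $s$. Thus $\ca N=\bbd\times N$ is a complex manifold, fibred
over $\bbd$ by the $N_s$. The \emph{leaves} $\bbd\times\{x\}$, which are the
isomonodromic deformations, are complex curves. The pull-back of $\omega$ is a
semipositive $(1,1)$-form whose kernel is tangent to the leaves, and the
pull-back of $L$ is holomorphic.

Let $t$ be a coordinate centred at $s\in\bbd$. Write $T^{0,1}_t$ as a graph over
$T^{0,1}_s$. By means of the K\"ahler form, this graph is given by a symmetric
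tensor $\beta(t)=t\kappa_s+O(t^2)$ in $S^2T^{1,0}_s$, holomorphic in $t$. We use
$\kappa_s$ both as a bilinear form on $(1,0)$-covectors and as a map from these
to vectors. Hitchin \cite[\S2]{Hitchin-flat} shows that $\kappa_s$ is a
holomorphic tensor on $N_s$ and that, up to a nonzero constant,
\begin{equation}\label{quadratic}
\kappa_s(\Phi,\Phi)=\langle\chi_s,\tr\Phi^2\rangle,
\end{equation}
where $\chi_s\in H^1(\Sigma_s,T\Sigma_s)$ is the Kodaira--Spencer class. Since
the family is not isotrivial, $\chi_s\neq0$ outside a discrete set.

Let $\xi$ be a real covector with $(1,0)$-part $p$ at $s$, and normalise lengths
so that $|\xi|_s=|p|$. In a unitary frame, $\xi$ takes the values
$\bar p+\beta p$ on the basis $\partial_{\bar z}+\beta\partial_z$ of $T_t^{0,1}$,
whose Gram matrix is $1-\beta\bar\beta$. Hence
\begin{equation}\label{norm}
|\xi|_t^2=|p|^2+2\re\beta(t)(p,p)+2|t|^2|\kappa_sp|^2+O(|t|^3).
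\end{equation}
These are the usual variational formulae for a Hodge norm; compare
\cite{Forni}. Likewise, the curvature along a leaf of the relative canonical
bundle $K$ of $\ca N$ is $|\kappa_s|^2\,i\,dt\wedge d\bar t$. The Schwarz lemma for
maps to the Siegel domain bounds $|\kappa_s|$ uniformly when $\partial_t$ has
hyperbolic length one. Consequently
\begin{equation}\label{schwarz}
\bigl|d_s\log|\xi|_s\bigr|\leq C,\qquad
\text{curvature of }K\text{ along a leaf}\ \leq\ C\eta .
\end{equation}

The covectors which do not grow form the subspace
$$U_x=\{\xi\in T_x^*N:\ \kappa_s\xi^{1,0}=0\text{ for all }s\}
=\{\xi\in T^*_xN:\ J_s\xi\text{ is independent of }s\}.$$
The field $U$ is $\Gamma$-invariant. The space $U_x$ is stable under every $J_s$,
and the restriction of $g_s$ to it is independent of $s$. Its symplectic
complement $U_x^\perp$ is also its orthogonal complement for every $g_s$.

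\begin{lemma}\label{sphere}
A $\Gamma$-invariant finite measure $\nu$ on the cosphere bundle of $N$ is
carried by $U$.
\end{lemma}

\begin{proof}
By \eqref{norm},
$$\partial_t\partial_{\bar t}\log|\xi|^2
=2\frac{|\kappa_sp|^2}{|p|^2}-\frac{|\kappa_s(p,p)|^2}{|p|^4}
\geq\frac{|\kappa_sp|^2}{|p|^2}.$$
So $u(s)=\int\log(|\xi|_s/|\xi|_0)\,d\nu$ is subharmonic. The invariance of $\nu$
makes $u(\gamma s)-u(s)$ constant, so $du$ descends to $S$, where it is bounded
by \eqref{schwarz}. Cut off the cusps along horocycles of length tending to zero.
Stokes' theorem shows that $u$ is harmonic, and the lemma follows.
\end{proof}

We also need a crude bound on the degeneration of the metrics in the cusps.

\begin{lemma}\label{growth}
The metric $g_s(x)$ is real analytic in $(s,x)$. In a fixed finite atlas of $N$,
the $C^j$ norms of $g_s$ and $g_s^{-1}$ are at most
$\exp\bigl(C_j(1+\dist(0,s))\bigr)$.
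\end{lemma}

\begin{proof}
Over a chart of $N$ take an analytic family of connections $A(x)$. A tangent
vector is represented by a derivative $a$ of $A$, and its squared norm is
$\min_uB_s(a+d_Au,a+d_Au)$. Here $B_s(a,b)=-\int\tr(a\wedge *_sb)$, and $u$ runs
over the $W^{1,2}$ sections of the adjoint bundle. The connections are
irreducible, so the form $B_s(d_Au,d_Au)$ is coercive, and the minimum is
obtained by inverting it. This gives analyticity.

By Royden's theorem \cite{Royden}, the map from $\bbd$ to Teichm\"uller space is
Lipschitz. So we may take the conformal structure $*_s$ to have dilatation
$\Lambda\leq\exp\bigl(C(1+\dist(0,s))\bigr)$ relative to $*_0$. Then
$\Lambda^{-1}B_0\leq B_s\leq\Lambda B_0$. The form above, its inverse and its
$x$-derivatives all have norm $O(\Lambda)$. Each $x$-derivative of $g_s$ is
therefore bounded by a polynomial in $\Lambda$, while $g_s\geq\Lambda^{-1}g_0$.
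\end{proof}

\section{The Hamiltonians}

We need the Hamiltonian form of the equations \cite{Krichever,Hurtubise} only in
local coordinates, where it can be read off from a K\"ahler potential. Let
$(s,q_1,\dots,q_d)$ be holomorphic coordinates on $\ca N$. Write
$\omega=\ddb\phi$ with $\phi$ real analytic, and set $p_i=\partial\phi/\partial q_i$.

\begin{proposition}\label{hamiltonian}
There is a holomorphic function $H(s,q,p)$ such that the leaves satisfy
$\dot q=H_p$, $\dot p=-H_q$. It is a polynomial of degree at most two in $p$, and
its quadratic part is a nonzero constant multiple of $\kappa_s(p,p)$.
\end{proposition}

\begin{proof}
Treat $\bar s,\bar q$ as independent variables. The map
$(\bar s,\bar q)\mapsto(\phi_s,\phi_q)$ has rank $d$, as $\omega$ does, and
$\phi_{q\bar q}$ is invertible. Hence $\phi_s=-H(s,q,\phi_q)$ for a holomorphic
$H$. Differentiating in $\bar s$ and $\bar q$ shows that
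$D=\partial_s+H_p\partial_q$ lies in the kernel of $\omega$, so that it is tangent
to the leaves. Differentiating in $q$ gives $Dp=-H_q$.

Up to sign, the variation of complex structure along $D$ is the restriction to
$N_s$ of $\bar\partial D$, namely $H_{pp}\phi_{q\bar q}\,d\bar q\otimes\partial_q$.
So $H_{pp}(s,q,\phi_q)$ is a nonzero constant multiple of $\kappa_s(q)$. For fixed
$s$, the set $\{p=\phi_q\}$ is totally real of maximal dimension. As $\kappa_s$ is
holomorphic, the identity holds for all $p$.
\end{proof}

For large $p$ the flow is thus approximated by the Hitchin flow of
\eqref{quadratic}. The form $\kappa_s$ may have small rank. Nevertheless, the
projection to $N_s$ of a general trajectory locally determines its momentum; in
the terminology of \cite{ABR}, the trajectory is ample.

\begin{proposition}\label{ample}
Suppose $\chi_s\neq0$, and let $X_0$ be the Hamiltonian vector field of
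\eqref{quadratic} on $T^*N_s$. At a general point of $T^*N_s$, no nonzero tangent
vector annihilates all the functions $X_0^jq_i$, $j\geq0$.
\end{proposition}

\begin{proof}
Let $\ca M$ be the moduli space of stable traceless Higgs bundles with the given
determinant, and $h:\ca M\to B$ the Hitchin map. The variety $\ca M$ is smooth and
quasi-projective, and $h$ is proper. The complement of $T^*N_s$ in $\ca M$ has
codimension at least two; see \cite[II.6]{Faltings}, \cite[\S5]{BGL} and, for
$n=2$, \cite[\S7]{Hitchin-self}. By \cite{Hitchin-stable,BNR}, a general fibre
$A$ of $h$ is a translate of the Prym variety of a smooth, connected, simply
branched spectral cover $\pi:\tilde\Sigma\to\Sigma_s$. Its open subset
$A^\circ=A\cap T^*N_s$ dominates $N_s$. The field $X_0$ extends to $\ca M$, and is
a nonzero constant field on $A$.

We first note that a divisor of $\ca M$ which is invariant under the flow of $X_0$
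misses the general fibre. Indeed $\Pic\ca M=\Pic N_s=\bbz$ \cite{Ramanan}, so a
divisor meeting the general fibre cuts out an ample divisor on it. But an ample
divisor on an abelian variety is fixed by only finitely many translations. It
follows that a rational function or vector field which is invariant under the
flow is regular along the general fibre.

The common kernel $\ca W$ of the differentials of the $X_0^jq_i$ does not depend
on the coordinates $q$. It is a rational distribution on $\ca M$, invariant under
the flow and tangent to the fibres of $T^*N_s\to N_s$. Suppose it is nonzero.
Since $A^\circ$ dominates $N_s$, the map $dh$ is generically injective on $\ca W$.
The image $dh(\ca W)\subset B$ defines a flow-invariant rational map from $\ca M$
to a Grassmannian, which must factor through $h$. So there is a nonzero rational
vector field on $B$ which lifts to a section $v$ of $\ca W$. The lift is unique,
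so $[X_0,v]=0$, and $v$ is regular along $A$. On $A^\circ$ it is an algebraic
family of traceless Higgs fields $\psi_a$ on the bundles $V_a$.

Let $\ca P$ be a Poincar\'e bundle on $\tilde\Sigma\times A$, with restrictions
$\ca P_y$ to $\{y\}\times A$. At a general point $z\in\Sigma_s$, the fibres of the
$V_a$ form the bundle $\bigoplus_{\pi(y)=z}\ca P_y$, and this is the eigenspace
decomposition of $\Phi_a(z)$. The entries of $\psi_a(z)$ are sections of
$\ca P_y^{-1}\otimes\ca P_{y'}$ on $A^\circ$, and they extend to $A$ by Hartogs'
theorem.

These line bundles are algebraically trivial. We claim that they are nontrivial
for $y\neq y'$. The monodromy of $\pi$ is the full symmetric group, so otherwise
all the $\ca P_y$ over a general $z$ are isomorphic. Their product is independent
of $z$, because $\det V_a$ is fixed. So $\ca P_y^{\otimes n}$, and hence
$\ca P_y$, is independent of $y$, which is absurd.

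The off-diagonal entries therefore vanish, and $\psi_a$ commutes with $\Phi_a$.
It is then multiplication by an element of
$$H^0(\tilde\Sigma,\pi^*K_{\Sigma_s})
=\bigoplus_{i=0}^{n-1}H^0(\Sigma_s,K_{\Sigma_s}^{1-i})\,\Phi_a^i
=H^0(\Sigma_s,K_{\Sigma_s})\oplus\bbc\,\Phi_a .$$
Being traceless, $\psi_a=c\Phi_a$, and $c\neq0$ is constant on $A$, again by
Hartogs' theorem. So along $A$ the field $v$ is $c$ times the Euler field of
$T^*N_s$. The Hamiltonian is quadratic, so $[v,X_0]=cX_0\neq0$, a contradiction.
\end{proof}

\begin{proposition}\label{generic}
a) The set of $x$ with $U_x\neq0$ lies in the zero set of a nonzero real
analytic function on $N$.

b) Suppose $\chi_s\neq0$. The vector fields $\kappa_s\alpha$, for $\alpha$ a local
holomorphic one-form, together with their iterated brackets, span $T^{1,0}N_s$
outside a proper algebraic subset $Z_s\subset N_s$.
\end{proposition}

\begin{proof}
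a) Let $X=\partial_s+H_p\partial_q-H_q\partial_p$. If $U_x\neq0$, there is a
nonzero $v\in T_xN\otimes\bbc$ which is of type $(0,1)$ for every $s$.
Differentiating the leaves in the direction $v$ gives a solution of the
linearised Hamilton equations with $\delta q\equiv0$ and
$\delta p=\phi_{q\bar q}v\neq0$. The successive $s$-derivatives of $\delta q$
vanish, so the matrix $(\partial_pX^jq_i)$ has rank less than $d$.

Now $X^jq_i$ is a polynomial in $p$ of degree at most $j$, whose part of degree
$j$ is $X_0^jq_i$. Fix $s$ with $\chi_s\neq0$. By Proposition \ref{ample}, some
$d\times d$ minor of the matrix has a nonzero leading part. This minor cannot
vanish identically on the totally real set $\{p=\phi_q\}$. So $U_x=0$ for some
$x$. At this point finitely many of the operators $R_i=J_{s_i}-J_0$ have no
common kernel, and $\det\sum R_i^*R_i$ is the required function.

b) Otherwise the brackets define, near a general point, a holomorphic foliation
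of positive codimension. Choose coordinates in which $q_d$ is constant on its
leaves. Then $\kappa_s(p,p)$ does not involve $p_d$. By induction neither does
any $X_0^jq_i$, contrary to Proposition \ref{ample}.
\end{proof}

From here on we use only the K\"ahler geometry of section 2 and Proposition
\ref{generic}. Both pass immediately from $N$ to $N\times N$, so the two
assertions of the theorem have the same proof.

\section{Invariant functions}

The norm of a function in the Sobolev space $W^{-1,2}(N_s)$ turns out to be
superharmonic in $s$. The computation resembles Toledo's proof that the energy of
harmonic maps is plurisubharmonic \cite{Toledo}.

\begin{proposition}\label{ergodic}
The action of $\Gamma$ on $(N,\vol)$ is ergodic.
\end{proposition}

\begin{proof}
Let $f\in L^2(N)$ be real and invariant. On $W^{1,2}(N)$ consider the scalar
products $Q_s(\psi,\psi)=\int(|d\psi|_s^2+\psi^2)$. Let $\varphi_s$ represent the
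functional $\psi\mapsto\int f\psi$ with respect to $Q_s$. Then
$u(s)=\int f\varphi_s\geq0$ is a smooth function on $S$.

Fix $s$, put $p=\partial\varphi_s$, and define
$\lambda(\psi)=\int\kappa_s(p,\partial\psi)$. Expand $Q_t=Q_s+Q'+Q''+\cdots$ by
order in $t$. The second order term of $u$ is
$$\|Q'(\varphi_s,\cdot)\|^2-Q''(\varphi_s,\varphi_s),$$
where the norm is dual to $Q_s$. By \eqref{norm},
$Q'(\varphi_s,\psi)=2\re(t\lambda(\psi))$. Averaging over the argument of $t$ gives
$$\partial_t\partial_{\bar t}u=2\|\lambda\|^2-2\|\kappa_sp\|^2_{L^2},$$
where $\|\lambda\|$ is the norm of $\lambda$ on complex-valued functions.

For complex $\psi$ one still has
$Q_s(\psi,\bar\psi)=\|\partial\psi\|_{L^2}^2+\|\psi\|_{L^2}^2$. Indeed, the two
sides differ by a multiple of the integral of the Poisson bracket of the real and
imaginary parts of $\psi$, and this integral is zero. Apply the Cauchy--Schwarz
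inequality at a function where $\lambda$ attains its norm. This gives
$\|\lambda\|<\|\kappa_sp\|_{L^2}$ unless $\kappa_sp=0$.

So $u$ is superharmonic and nonnegative on $S$, hence constant, and
$\kappa_s\partial\varphi_s=0$ for all $s$. Then $Q'(\varphi_s,\cdot)=0$, so that
$\varphi_s=\varphi$ is independent of $s$, and $d\varphi(x)\in U_x$ almost
everywhere. By Proposition \ref{generic}a), $\varphi$ is constant, and so is $f$.
\end{proof}

\section{Invariant submanifolds}

Let $\mu$ be a $\Gamma$-invariant probability measure on $N$ which gives positive
mass to some real analytic submanifold of positive codimension. Submanifolds are
embedded and connected, but need not be closed. Choose one, $Y$, of least
dimension with $\mu(Y)>0$, and put $Y^\infty=\bigcup_\gamma\gamma Y$.

The zero set of a nonzero analytic function on $Y$ is a countable union of
submanifolds of smaller dimension. So an analytic function, or section of a
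bundle, which vanishes on a subset of $Y$ of positive measure vanishes
identically. For the same reason, two translates of $Y$ have the same germ at
almost every point of their intersection. Thus $Y^\infty$ has, $\mu$-almost
everywhere, well defined and $\Gamma$-invariant tangent, normal and conormal
spaces.

\begin{proposition}\label{conormal}
For $\mu$-almost every $x\in Y^\infty$, the conormal space at $x$ is not contained
in $U_x$.
\end{proposition}

\begin{proof}
Suppose the contrary. By analyticity, the conormal space of $\gamma Y$ then lies
in $U$ at every point, for every $\gamma$. We shall construct a nonconstant
invariant function.

\smallskip\noindent\emph{Step 1: sections vanishing along $Y^\infty$.}
Let $E$ be the holomorphic bundle on $\bbd$ with fibres
$H^0(N_s,L^m\otimes K)$ and the $L^2$ metric. By Berndtsson's theorem on adjoint
direct images of semipositive line bundles \cite[Theorem 1.2]{Berndtsson}, $E$ has
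semipositive curvature. Let $F^i\subset E$ be the subbundle whose sections vanish
to order at least $i$ along $\bbd\times Y^\infty$. Each leaf imposes linear
conditions which are holomorphic in $s$. So, outside a discrete set of $s$, the
fibre $F^i_s$ consists of all the sections on $N_s$ which vanish to order at least
$i$ on $Y^\infty$.

If $\xi$ is conormal to $\gamma Y$, then
$\xi(\kappa_s\alpha)=\alpha(\kappa_s\xi^{1,0})=0$. So the real and imaginary parts
of the fields $\kappa_s\alpha$ are tangent to $\gamma Y$, and so are those of
their brackets. Hence $Y^\infty\subset Z_s$. Fix an $s$ with $\chi_s\neq0$ outside
the countably many discrete sets above, and a nonzero section $\tau$ of some
$L^a$ on $N_s$ which vanishes on $Z_s$. Take $m=2aj$ with $j$ large, and write
$F=F^j$. Then $F_s\supset\tau^jH^0(N_s,L^{m/2}\otimes K)$, so that
\begin{equation}\label{rank}
\rk F\geq c\rk E,
\end{equation}
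with $c>0$ independent of $m$.

\smallskip\noindent\emph{Step 2: the curvature of $E/F$.}
For a Hermitian bundle $G$, write $\Theta(G)$ for the curvature of $\det G$. With
the quotient metric, $\Theta(E/F)\geq0$, and this form descends to $S$. We claim
that
\begin{equation}\label{mass}
\int_S\Theta(E/F)\leq C\rk E,
\end{equation}
with $C$ independent of $m$.

Let $\sigma$ be a holomorphic section of $F^i$, and let $x\in\gamma Y$. The term
$\sigma^{(i)}(s,x)$ of degree $i$ in the Taylor series of $\sigma(s)$ at $x$
depends holomorphically on $s$. It lies in the $i$-th symmetric power of the
complexified conormal space, tensored with $L^m\otimes K$. Along the leaf, $L$ is
flat and the metric on the conormal space is constant. So \eqref{schwarz} gives
$$\ddb\log|\sigma^{(i)}(s,x)|^2\geq-C\eta$$
as a function of $s$, with $C$ independent of $i$ and $m$. This is the essential
use of our supposition.

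Give $F^i/F^{i+1}$ the seminorm $\int_{Y^\infty}|\sigma^{(i)}|^2d\mu$. By the
minimality of $Y$, it is a norm outside a discrete set of $s$. The Gram
determinant of a holomorphic frame $\sigma_1,\dots,\sigma_\rho$ is
$$\frac1{\rho!}\int\Bigl|\sum_{w\in S_\rho}\operatorname{sgn}(w)\,
\sigma^{(i)}_{w(1)}(s,x_1)\otimes\dots\otimes\sigma^{(i)}_{w(\rho)}(s,x_\rho)
\Bigr|^2d\mu(x_1)\cdots d\mu(x_\rho).$$
The logarithm of the integrand, and therefore that of the integral, satisfies
$\ddb\geq-C\rho\,\eta$. The product of these determinants over $i<j$ is a singular
metric on $\det(E/F)$. Let $e^u$ be its ratio to the quotient metric. Then $u$ is
$\Gamma$-invariant, and on $S$
\begin{equation}\label{ddu}
\ddb u\geq\Theta(E/F)-C\rk E\cdot\eta .
\end{equation}

An element of $E_s$ is an $L^m$-valued $d$-form which is closed and coclosed for
$g_s$. The constants in the interior estimates for this elliptic system depend
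polynomially on the bounds of Lemma \ref{growth}. So its derivatives of order
less than $j$ are bounded by $\exp\bigl(C_m(1+\dist(0,s))\bigr)$ times its $L^2$
norm, and $u\leq C'_m(1+\dist(0,s))$. In a cusp with coordinate $t$, the mean of
$u$ over the circle $|t|=e^{-y}$ is then at most $O(\log y)$. Its derivative in
$y$ has lower limit at most zero as $y\to\infty$. Integrating \eqref{ddu} over
suitable truncations of $S$ gives \eqref{mass}.

\smallskip\noindent\emph{Step 3: a plurisubharmonic function.}
Let $\bbd_R=\{|s|<R\}$, with $1/2<R<1$. The constants $C_R$ below do not depend on
$m$. By the factorisation theorem for positive matrix functions on the circle
\cite{WM}, $F$ has a holomorphic frame $(\sigma_b)$ on $\bbd_R$ which is
orthonormal on the boundary. As in Step 2,
$\ddb\log\|\sigma_b\|^2\geq-C\eta$, so $\|\sigma_b\|\leq C_R$ on $\bbd_R$.

The logarithm $v$ of the Gram determinant of this frame vanishes on the boundary,
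and
$$\ddb v=-\Theta(F)=\Theta(E/F)-\Theta(E)\leq\Theta(E/F).$$
By \eqref{mass} and the Green representation, the mean of $v$ over $\bbd_{1/2}$ is
at least $-C_R\rk E$. Hadamard's inequality gives
$v\leq\sum_b\log\|\sigma_b\|^2$. So by \eqref{rank} one of the $\sigma_b$, say
$\sigma$, satisfies $\log\|\sigma\|^2\geq-C_R$ at some point of $\bbd_{1/2}$.

Consider $\phi_m=\frac1m\log|\sigma|^2$ on $\bbd_R\times N$. It satisfies
$\ddb\phi_m\geq-\omega-O(1/m)$. The mean value inequality bounds it above by
$o(1)$ on compact sets. Its maximum on $\overline{\bbd}_{1/2}\times N$ is at least
$-C_R/m$, and its Lelong numbers on $\bbd_R\times Y^\infty$ are at least $1/a$.

Let $m\to\infty$, and then $R\to1$, along subsequences. We use the compactness of
plurisubharmonic functions, Hartogs' lemma, and the upper semicontinuity of Lelong
numbers. The limit is an $\omega$-plurisubharmonic function $\phi\leq0$ on all of
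$\ca N$. Its maximum on $\overline{\bbd}_{1/2}\times N$ is zero, and its Lelong
numbers on $\bbd\times Y^\infty$ are at least $1/a$.

\smallskip\noindent\emph{Step 4: an invariant function.}
Let $\phi^*$ be the upper semicontinuous regularisation of
$\sup_\gamma\phi\circ\gamma$. It is $\omega$-plurisubharmonic, nonpositive and
$\Gamma$-invariant. Near a point $o$ of $\bbd\times Y$, the Schwarz lemma for
Lelong numbers gives $\phi\circ\gamma\leq\frac1a\log\dist(\cdot,o)+C$, uniformly
in $\gamma$. So $\phi^*(o)=-\infty$, and $\phi^*$ is not constant.

On the other hand, $\phi^*$ is subharmonic on the leaves. So for $c=1,2$ the
function $s\mapsto\int_Ne^{c\phi^*(s,x)}d\vol$ is bounded and subharmonic on $S$,
hence constant. On almost every leaf, then, $e^{\phi^*}$ and its square are both
harmonic, and $\phi^*$ is constant. Thus $\phi^*$ is almost everywhere an
invariant function of $x$ alone. By Proposition \ref{ergodic} it is constant, a
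contradiction.
\end{proof}

\section{Escape from a submanifold}

We keep $\mu$ and $Y$, and measure lengths with $g_0$. Fix a finite symmetric
generating set of $\Gamma$, and consider the simple random walk. Any invariant
measurable subquotient of $TN$ or $T^*N$ has Lyapunov exponents, which are
invariant functions of $x$, defined $\mu$-almost everywhere. A random word has
the same law as its inverse and $\mu$ is invariant, so
\begin{equation}\label{symmetry}
\lambda_{\min}=-\lambda_{\max}.
\end{equation}

Call a sequence of unit vectors $f_\alpha\in L^2(N)$ \emph{almost invariant} if
$\|f_\alpha\circ\gamma-f_\alpha\|\to0$ for every $\gamma\in\Gamma$.

\begin{proposition}\label{escape}
Suppose that $\mu$ is the weak limit of $|f_\alpha|^2\vol$ for an almost invariant
sequence. Then the exponents of the normal bundle of $Y^\infty$ vanish
$\mu$-almost everywhere.
\end{proposition}

The proof uses no complex geometry. It combines the counting in Ruelle's entropy
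inequality with a Jacobian estimate in the manner of Kozlovski \cite{Kozlovski}.
For the latter we need Yomdin's lemma \cite{Yomdin}, \cite[\S3]{Gromov}, in the
following form. Call a map $[0,1]^l\to\bbr^{2d}$ \emph{small} if its derivatives
of orders $1,\dots,r$ are bounded by one. Let $\psi$ be small, and let $b$ be a map
to $\bbr^{2d}$, defined near its image, whose derivatives of these orders are
bounded by $\Lambda\geq1$. Then the preimage of the unit ball under $b\circ\psi$
is covered by the images of at most $C(r,d)\Lambda^{l/r}$ maps
$\rho:[0,1]^l\to[0,1]^l$ for which $b\circ\psi\circ\rho$ is small.

\begin{proof}
Suppose not. By \eqref{symmetry} there are an invariant set
$\Omega\subset Y^\infty$ of positive measure, an integer $l\geq1$ and a number
$\delta>0$ with the following properties. On $\Omega$, the bundle $TN$ has exactly
$l$ positive exponents, all greater than $2\delta$. The top exponent of the
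normal bundle is also greater than $2\delta$. As the action is symplectic, $TN$
has $l$ negative exponents. Fix an integer
\begin{equation}\label{M}
M>16/\mu(\Omega)^2 .
\end{equation}

\smallskip\noindent\emph{Step 1: choosing $M$ elements of $\Gamma$.}
For a linear map $A$ with singular values $s_1\geq\dots\geq s_{2d}$, put
$\Delta(A)=\prod\max(1,s_i)$, and let $P^j(A)$ be the span of the $j$ least
expanded singular directions. Let $b_1,\dots,b_M$ be words of length $\ell$. Say
that $x\in\Omega$ is \emph{good} for them if the maps $A_i=D_xb_i$ satisfy:
\begin{itemize}
\item[(i)] $s_l(A_i)>e^{\delta\ell}s_{l+1}(A_i)$;
\item[(ii)] $\|\wedge^lA_i\|>e^{-\delta\ell/4}\Delta(A_i)$;
\item[(iii)] the map induced by $A_i$ on normal spaces has norm greater than
$e^{\delta\ell}$;
\item[(iv)] for $i\neq j$, the wedge product of the unit multivectors of
$P^l(A_i)$ and $P^{2d-l}(A_j)$ has norm greater than $\theta$.
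\end{itemize}
Singular values occur in reciprocal pairs, so (i) makes the spaces in (iv) well
defined.

Choose the words independently at random. By Oseledets' theorem, (i)--(iii) hold
with probability tending to one as $\ell\to\infty$. Moreover $P^l(A_i)$ converges
to the space of vectors with negative exponent for the $i$-th walk, and
$P^{2d-l}(A_j)$ to the space of vectors with nonpositive exponent for the $j$-th.
By symmetry we may regard these two walks as the past and the future of one
two-sided walk. The two limits are then its unstable and centre-stable spaces,
which are complementary. So, for a suitable $\theta>0$ independent of $\ell$,
(iv) holds for large $\ell$ with probability as near one as we please.

The inverses of the words have the same law. By Fubini's theorem, for every large
$\ell$ there are therefore words $a_1,\dots,a_M$ and a compact set
$G\subset\Omega$, with $\mu(G)\geq\frac34\mu(\Omega)$, whose points are good both
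for $(a_i)$ and for $(a_i^{-1})$. We can take $G$ to be a finite disjoint union of
compact subsets of translates $\gamma Y$, on each of which the tangent spaces of
$Y^\infty$ are those of $\gamma Y$. For $b=a_i^{\pm1}$ put $G_b=G\cap b^{-1}G$, so
that $\mu(G_b)\geq\frac12\mu(\Omega)$. For small $\epsilon$, to be chosen last, let
$$O_i=\{x:\ \dist(x,G_{a_i})<\epsilon,\ \dist(a_ix,G_{a_i^{-1}})<\epsilon\}.$$
This is an open neighbourhood of $G_{a_i}$.

Form a bipartite graph on two copies of $N$. For each $i$ and each $x\in O_i$,
join $x$ on the left to $a_ix$ on the right. We shall show that the component of
$\vol$-almost every vertex is a finite tree.

\smallskip\noindent\emph{Step 2: counting itineraries.}
Consider a path $x_0,\dots,x_t$ which does not backtrack, with $x_{j+1}=b_jx_j$.
Then $b_{j-1}^{-1}$ and $b_j$ belong to the same list, either $(a_i)$ or
$(a_i^{-1})$, and have different indices in it. Fix a maximal
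$\epsilon$-separated subset of $G$, and choose points $z_j$ of it within
$2\epsilon$ of $x_j$. Call the sequence of the $z_j$ and $b_j$ an
\emph{itinerary}. For each pair $(z,b)$ which occurs, choose $y\in G_b$ within
$3\epsilon$ of $z$, and put $\Delta(z,b)=\Delta(D_yb)$.

Given $(z_j,b_j)=(z,b)$, the number of possibilities for $z_{j+1}$ is at most
\begin{equation}\label{count}
Ce^{-\delta\ell}\Delta(z,b),
\end{equation}
where $C$ depends only on $d$. To see this, let $A=D_yb$, and let
$T\subset T_{by}N$ be the tangent space of $Y^\infty$. Let $\ca E$ be the ellipsoid
obtained from the image of the unit ball under $A$ by replacing each semi-axis
$s_i$ with $\max(1,s_i)$. Use normal coordinates at $by$, rescaled by
$1/\epsilon$. As $\epsilon\to0$, the possible $z_{j+1}$ lie in $C\ca E$ and within
$o(1)$ of $T$, and they are $\frac12$-separated. Their number is thus at most a
constant times the volume of $\ca E\cap T$.

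For an ellipsoid, the product of this volume with the volume of the projection to
$T_{by}N/T$ is a constant times the total volume, so a constant times $\Delta(A)$.
The projection contains the unit ball and, by (iii), a vector of length
$e^{\delta\ell}$. This proves \eqref{count}.

\smallskip\noindent\emph{Step 3: the volume following an itinerary.}
Fix an itinerary. Let $W$ be the set of initial points of the paths which follow
it, and let $w=b_{t-1}\cdots b_0$. For small $\epsilon$, the open conditions (i)
and (iv) hold at every $x_j$. Write $A_j=D_{x_j}b_j$.

By (i), the map $\wedge^lA_j/\|\wedge^lA_j\|$ is within $e^{-\delta\ell}$ of a rank
one map $u_j\otimes v_j^*$. Here $u_j$ is the unit multivector of $P^l(A_j^{-1})$,
and $v_j^*$ is the wedge product with the unit multivector of $P^{2d-l}(A_j)$. By
(iv), $|v_{j+1}^*(u_j)|>\theta$. So, if $\ell$ is large, $\wedge^lA_j$ sends the
cone $\{|v_j^*(u)|\geq\frac\theta2|u|\}$ into the next such cone, and multiplies
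lengths in it by at least $\frac\theta2\|\wedge^lA_j\|$. With (ii), this gives
\begin{equation}\label{lower}
\|\wedge^lD_xw\|\geq\Bigl(\frac\theta4e^{-\delta\ell/4}\Bigr)^t
\prod_{j<t}\Delta(z_j,b_j),\qquad x\in W.
\end{equation}

Let $\Lambda\geq1$ bound the Lipschitz constants of the generators. Choose $r$,
independently of $\ell$, with $\Lambda^{l/r}\leq e^{\delta/4}$. In normal
coordinates at the $z_j$, rescaled by $1/2\epsilon$, and on balls of any fixed
radius, the maps $b_j$ have derivatives of orders $1,\dots,r$ bounded by
$2\Lambda^\ell$ once $\epsilon$ is small.

Take a slice of the unit ball at $z_0$ parallel to a coordinate $l$-plane. Apply
Yomdin's lemma $t$ times, discarding at each stage the pieces which miss the unit
ball. The image under $w$ of the part of the slice lying in $W$ is then covered by
at most $C(C(r,d)e^{\delta\ell/4})^t$ small maps. This bounds its
$l$-dimensional volume, which is the integral of the Jacobian of $w$ along the
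slice, since $w$ is injective. Integrating over parallel slices and summing over
coordinate planes, we obtain
\begin{equation}\label{upper}
\int_W\|\wedge^lD_xw\|\,d\vol\leq C\bigl(C(r,d)e^{\delta\ell/4}\bigr)^t .
\end{equation}

Divide \eqref{upper} by \eqref{lower}, and sum over itineraries using
\eqref{count}. The factors $\Delta(z_j,b_j)$ cancel. The set of initial points of
non-backtracking paths of length $t$ thus has volume at most
$$C_\epsilon\bigl(C(r,d)M\theta^{-1}e^{-\delta\ell/2}\bigr)^t .$$
Since $r$, $M$ and $\theta$ do not depend on $\ell$, we can fix $\ell$ so that
this tends to zero with $t$. At almost every vertex, the non-backtracking paths
then have bounded length. So the component of that vertex is finite and has no
cycles.

\smallskip\noindent\emph{Step 4: trees.}
Choose measurably a root in each finite tree, and orient the edges towards it.
Every vertex has at most one outgoing edge and at most $M$ incoming ones. For an
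edge from $x$ to $x'$, use
$$2|f(x)f(x')|\leq M^{1/2}|f(x)|^2+M^{-1/2}|f(x')|^2 .$$
The $a_i$ preserve volume, so integrating over all the edges gives
$$\sum_{i=1}^M\int_{O_i}|f(x)f(a_ix)|\,d\vol\leq2M^{1/2}\|f\|_{L^2}^2 .$$
For $f=f_\alpha$, the lower limit of the left side is at least
$\sum\mu(O_i)\geq\frac12M\mu(\Omega)$. This contradicts \eqref{M}.
\end{proof}

\section{The spectral gap}

We need one more general result, Ledrappier's form of Furstenberg's criterion
\cite{Ledrappier}; see also \cite{AV}. Let $\Gamma$ act, preserving a finite
measure, on the base of a nonzero measurable vector bundle, and linearly on the
bundle, with the generators bounded in norm. If all the Lyapunov exponents of the
random walk are equal, then the projectivised bundle carries a
$\Gamma$-invariant measure lying over the given one.

\begin{proof}[Proof of Theorem \ref{main}]
If there is no gap, there is an almost invariant sequence $f_\alpha$ with mean
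zero. Its weak limit points are invariant, so it tends weakly to zero by
Proposition \ref{ergodic}. A subsequence then has a microlocal defect measure
\cite{Gerard}. This is a probability measure $\nu$ on the cosphere bundle such
that, for every classical pseudodifferential operator $P$ of order zero,
$\langle Pf_\alpha,f_\alpha\rangle$ tends to the $\nu$-integral of the principal
symbol of $P$. Its projection to $N$ is $\mu=\lim|f_\alpha|^2\vol$.

Principal symbols are natural under diffeomorphisms, so $\nu$ is
$\Gamma$-invariant. By Lemma \ref{sphere}, $U_x\neq0$ for $\mu$-almost every $x$.
By Proposition \ref{generic}a), $\mu$ is carried by a proper analytic subset of
$N$. We may therefore choose $Y$ as in section 5.

Project the conormal bundle of $Y^\infty$ to $U^\perp$ along $U$. By Proposition
\ref{conormal}, the image is an invariant subbundle of $U^\perp$ which is almost
everywhere nonzero. By Proposition \ref{escape}, the exponents of the conormal
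bundle vanish. The projection is equivariant and does not increase lengths, so by
\eqref{symmetry} the exponents of the image vanish too. Ledrappier's theorem now
gives a nonzero invariant measure on the cosphere bundle which is carried by
$U^\perp$. This contradicts Lemma \ref{sphere}.
\end{proof}

\begin{corollary}
For every family which is not isotrivial:

a) Integration against $\vol$ is the only $\Gamma$-invariant mean on
$L^\infty(N)$.

b) Let $P$ be the average over a finite symmetric generating set of $\Gamma$
containing the identity. There is $\rho<1$ such that, for every $f\in L^2(N)$,
one has $P^tf-\int f=O(\rho^t)$, both in $L^2$ and almost everywhere.

c) Let $L^2_0(N)$ be the space of functions of mean zero. Its tensor product with
any unitary representation of $\Gamma$ has no almost invariant vectors.

d) Suppose $S$ is a curve. The flow on
$\Gamma\backslash(PSL(2,\bbr)\times N)$, which moves the Riemann surface along a
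hyperbolic geodesic of $S$ and deforms the connection isomonodromically, is
exponentially mixing on smooth compactly supported functions. In particular, this
holds for the flow of Forni and Goldman over every Teichm\"uller curve.
\end{corollary}

\begin{proof}
Part a) follows from the gap by \cite{Rosenblatt}. For b), the gap says that $P$
has norm less than one on $L^2_0(N)$, and one applies the Borel--Cantelli lemma.
If c) failed, $L^2_0(N)$ would be an amenable representation. Its tensor product
with its conjugate would then have almost invariant vectors \cite{Bekka},
contrary to the gap on $N\times N$.

For d), the $L^2$ space of the total space is the sum of
$L^2(\Gamma\backslash PSL(2,\bbr))$ and the representation induced from
$L^2_0(N)$. The first has a spectral gap, because $S$ has finite area. The second
then has no almost invariant vectors, by the theorem and
\cite[III.1.11]{Margulis}. For a unitary representation of $PSL(2,\bbr)$ without
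almost invariant vectors, the matrix coefficients of smooth vectors decay
exponentially along the diagonal subgroup \cite{Ratner}. For a Teichm\"uller
curve, we pass to a finite cover which carries a family with a section; the
hyperbolic geodesics are then the Teichm\"uller geodesics.
\end{proof}

\end{document}
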